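# One-Bit Inference, Local Privacy, and Statistical Queries: A Near-Linear Equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each of several players holds one sample from an unknown distribution and reveals a single bit, or a locally private message, to a referee. We show that, for every inference task, the number of players needed is determined by a query game without sampling noise. In this game an algorithm asks for expectations, pays $1/\tau^2$ for tolerance $\tau$, and receives answers whose errors are chosen by an adversary. It is classical that such a statistical query algorithm of cost $Q$ can be run with $\tilde O(Q)$ players. We prove a converse: any interactive protocol with $n$ players can be simulated at cost $n^{1+o(1)}$. The best earlier simulation has cost of order $n^2$. We also show that the simulation must be adaptive, since some noninteractive protocols require non-adaptive queries of cost $n^{3/2-o(1)}$. The proof uses rejection sampling to merge many weakly informative bits into a few strongly informative ones, and applies this step recursively.

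## I. Introduction

When data are spread over many devices, bandwidth or privacy may allow very little to be revealed about each sample. Acharya, Canonne, and Tyagi [1] asked how many players a given inference task needs under such constraints. They answered the question for distribution learning and identity testing, and much of the later work has also proceeded one task at a time.

Many protocols in this area have the same form. The referee wants the expectation of some function to accuracy $\tau$, so it assigns about $1/\tau^2$ players to that function and averages their messages. The analysis uses only the fact that each average is accurate. Such a protocol is a *statistical query* algorithm [4], and it still works if the errors are chosen by an adversary.

A general protocol appears to have much more at its disposal. Every player can evaluate a different function, so that no single expectation is estimated with any accuracy. The referee can then combine the messages nonlinearly, relying on their errors being independent and unbiased. This leads to the following question.

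> *Is there any inference task for which sampling noise is substantially more useful than adversarial noise of the same size?*

The two models are known to be polynomially equivalent [5], [6], [7]. However, the best known simulation turns $n$ players into $n$ queries of tolerance about $1/\sqrt n$, which take $n^2$ players to answer. This loss is larger than the gaps at stake in [1], such as $k$ versus $k^{3/2}$ players for identity testing.

We show that the answer is no. The loss can be reduced to a factor $n^{o(1)}$, for all tasks at once.

### A. Main results

Write $p(f)$ for the expectation of $f$ under the unknown distribution $p$. A query consists of a function $f$ with values in $[0,1]$ and a tolerance $\tau\in(0,1]$.

- An *additive oracle* returns any $v$ with $|v-p(f)|\le\tau$.
- A *root oracle* returns any $v\in[0,1]$ with $|\sqrt v-\sqrt{p(f)}|\le\tau$.

These are the oracle STAT of [4] and the form of VSTAT given in [8]. The *cost* of an algorithm is the largest value of $\sum_t1/\tau_t^2$ over its runs. For a sufficiently large absolute constant $c$, let
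$$\Gamma(N)=\exp\big(c\sqrt{\ln N\cdot\ln\ln (N+16)}\big)=N^{o(1)}.$$

**Theorem 1.** *Let $n\ge1$, $\delta\in(0,1/2]$, and $\varrho\in(0,1]$.*

1. *Every interactive one-bit protocol with $n$ players can be simulated with a root oracle at cost $n\,\Gamma(n/\delta)/\delta^3$.*
2. *Every sequentially interactive $\varrho$-locally private protocol with $n$ players can be simulated with an additive oracle at cost $\varrho^2n\,\Gamma(n/\delta)/\delta^3$.*

*In both cases, for every $p$ and every strategy of the oracle, the output of the simulation is within total variation distance $\delta$ of the output of the protocol.*

The bounds do not depend on the alphabet, and the simulation does not depend on the task.

Let $n(\mathcal P,\beta)$ be the least number of one-bit players that solve a task $\mathcal P$ with error probability $\beta$. Let $Q(\mathcal P,\beta)$ be the least cost of doing so with a root oracle. Together with the standard converse (Proposition 9), Theorem 1 gives the following characterization.

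**Corollary 2.** *For every task $\mathcal P$ and all constants $\beta,\delta>0$,*
$$Q(\mathcal P,\beta+\delta)\le n(\mathcal P,\beta)^{1+o(1)}\qquad\text{and}\qquad n(\mathcal P,\beta+\delta)\le\tilde O\big(Q(\mathcal P,\beta)\big).$$
*Likewise, if $n_\varrho$ is the number of $\varrho$-private players needed, then $\varrho^2n_\varrho$ equals the cost with an additive oracle, up to a factor $n_\varrho^{o(1)}$ and the same slack in the error probability.*

For lower bounds, this makes adversary arguments a complete method: they apply to all interactive protocols and lose only a factor $n^{o(1)}$. For upper bounds, it gives a normal form. At almost no cost in players, every one-bit protocol can be replaced by one in which the referee sees only the number of ones sent by each group of players, and each such count may be corrupted by its square root.

Our simulation is adaptive even when the protocol uses simultaneous messages. This cannot be avoided.

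**Theorem 3.** *For every large $d$ there is a task on an alphabet of size $4d$ that a private-coin simultaneous protocol solves with $O(d^2\log d)$ one-bit players, while every non-adaptive algorithm with a root oracle has cost $\Omega(d^3/\log^2d)$.*

The table compares the bounds for constant $\delta$ and $\varrho$.

| Simulation of $n$ players | Queries | Cost |
|---|---|---|
| Kasiviswanathan et al. [6] | $O(n)$, of tolerance $\Theta(1/n)$ | $O(n^3)$ |
| Feldman et al. [7] | $n$, of tolerance $\Theta(1/\sqrt n)$ | $O(n^2)$ |
| Theorem 1 | adaptive, of varying tolerance | $n^{1+o(1)}$ |
| Any non-adaptive one (Theorem 3) | arbitrary | at least $n^{3/2-o(1)}$ |

The results have three limitations. We do not know whether $\Gamma$ can be made polylogarithmic. For messages of $\ell$ bits, the characterization holds only up to a further factor $2^\ell$ (Corollary 10). Finally, private players speak only once; protocols that revisit players can be exponentially stronger [17].

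### B. Proof techniques

*Why the direct simulation is expensive.* A player's bit is a coin whose bias is an expectation under $p$. If we estimate each bias to within $\tau$ and toss the coins ourselves, the simulated transcript has a log-likelihood ratio of order $\tau\sqrt n$ against the true one. This forces $\tau\approx1/\sqrt n$.

*Merging coins.* We do this only for a block of $b$ coins, with $\tau\approx1/\sqrt b$, and then remove the error by rejection sampling. The likelihood ratio of the block is unknown. However, its logarithm is, to first order, the expectation of a single function, namely a randomly signed sum of the block's functions. This sum has norm about $\sqrt b$ rather than $b$, so a coin with that bias costs about as much as the $b$ coins it replaces. The higher-order terms can be sampled exactly at the same cost.

*Recursion.* We obtain an algorithm with about $b$ times fewer coins, each about $b$ times more expensive. It also makes queries to the adversary, of total cost about $bn$. We apply the same step to the new algorithm, and repeat. Each level multiplies the total cost of the coins by $\operatorname{polylog}n$, while the factor $b$ is paid only on the queries of each level and does not compound. The overhead is therefore $b^{O(1)}(\log n)^{O(\log n/\log b)}$, which is $\Gamma(n)$ for the best $b$.

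The algorithm being rewound itself talks to an adversary, and that adversary sees all the rejected attempts. We control this with a potential argument based on the value of the game.

### C. Related prior work

Statistical queries were introduced by Kearns [4]. Their polynomial equivalence with reading a few bits per sample is due to Ben-David and Dichterman [5], and was sharpened in [7] and [10]. The equivalence with local privacy is due to Kasiviswanathan et al. [6]. Feldman [8] characterized the number of queries needed at a fixed tolerance, which yields a characterization of one-bit sample complexity up to a polynomial. To our knowledge, no subquadratic general simulation was known. The results of [15] and [16] compare two adversaries that corrupt the data, which is a different question.

Several of our ingredients are borrowed. Simulating a private message by rejection sampling appears in [6] and [11]. Proposing a block of a transcript and then correcting it comes from protocol compression [12]; Braverman and Mao [13] use blocks in a similar way to simulate many noisy bits with a few noiseless ones. Producing an event of probability $e^{-x}$ from a Poisson number of trials is a standard device in exact simulation [14]. Estimating the mean of an unbounded function with VSTAT is due to Feldman [9]. The new parts are the merging step, which is valid against an adversarial oracle, and its recursive use.

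### D. Relation to distributed simulation

The simulate-and-infer strategy of [1] reproduces samples from messages. Theorem 1 goes one step further down and reproduces messages from approximate expectations.

Sharp lower bounds under information constraints have mostly come from the contraction of divergences [2], [3]. Theorem 1 shows that, for one bit and for local privacy, a worst-case argument of almost the same strength always exists. It also supports the heuristic proposed in [1] that good protocols come from well-chosen random hashes: for any simple null hypothesis, comparing hashed frequencies with their null values is nearly optimal (Corollary 11).

### E. Organization

Sections II and III fix the notation and the models. Section IV shows how to remove coins from an algorithm. Section V proves Theorem 1 and its consequences, and Section VI proves Theorem 3.

## II. Notation and preliminaries

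The alphabet $\mathcal X$ is an arbitrary finite set. For $g\colon\mathcal X\to\mathbb R$ we write $p(g)=\sum_xp(x)g(x)$ and $\|g\|_r=p(|g|^r)^{1/r}$. The symbols $c_1,c_2,\dots$ denote absolute constants, and $\tilde O$ hides logarithmic factors.

We use Burkholder's square function inequality [18]. If $d_1,d_2,\dots$ is a finite sequence of martingale differences in a Hilbert space and $q\ge2$, then
$$\mathbb E\Big\|\sum_td_t\Big\|^q\le q^q\,\mathbb E\Big(\sum_t\|d_t\|^2\Big)^{q/2}.\tag{1}$$

## III. The setup: protocols and query algorithms

### A. Protocols

Players $1,\dots,n$ hold independent samples from $p$ and speak in turn.

In a *one-bit protocol*, player $t$ with sample $x$ sends $1$ with probability $f_t(x)$ and $0$ otherwise. In a *$\varrho$-private protocol*, the player sends a message $y$ from a finite set with probability $W_t(y\mid x)$, where $W_t(y\mid x)\le e^\varrho W_t(y\mid x')$ for all $x,x',y$.

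The choice of $f_t$ or $W_t$ may depend on public coins and on earlier messages. The protocol is *simultaneous* if it does not depend on earlier messages. The referee computes an output from the messages and the public coins, and we write $P_p$ for the law of this output.

A *task* is a class of distributions, each with a set of acceptable outputs.

### B. Query algorithms

A query algorithm is randomized and may choose each query from the earlier answers. The oracle knows $p$ and everything that has happened so far, including the algorithm's past random choices. The algorithm must succeed against every such oracle. It is *non-adaptive* if it submits all its queries at once.

In the simulation we condition on the public coins of the protocol. All the algorithms we construct then take a bounded number of steps, and each random choice has finitely many outcomes.

## IV. Replacing coins by estimates

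### A. Mixed algorithms

We interpolate between protocols and query algorithms. Fix an exponent $r\ge2$. A *mixed algorithm* may make two kinds of requests, each with a function $g\colon\mathcal X\to\mathbb R$ and a declared size $\sigma>0$.

- An *estimate* $(g,\sigma,\tau)$ returns a number within $\tau$ of $p(g)$, chosen by the oracle. It costs $\sigma^2/\tau^2$.
- A *coin* $(g,\sigma)$ returns a fresh random sign with mean $p(g)$. It costs $\sigma^2$.

A request is *legal* if $\|g\|_r\le\sigma$ and, in the case of a coin, $|p(g)|\le0.9$. A run *crashes* at its first illegal request. An algorithm may also crash deliberately.

An algorithm has *parameters* $(Q,F,\lambda)$ if, on every sequence of answers, its estimates cost at most $Q$ in total, its coins cost at most $F$ in total, and each coin costs at least $\lambda$.

Fix $p$ and a payoff function $\varphi$ from outputs to $[0,1]$. For $M\ge1$, let $\operatorname{val}_M(A)$ be the supremum, over all oracles, of the expected payoff of $A$ when a crash pays $M$. None of the constructions below depends on $p$, $\varphi$, or $M$.

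### B. Merging coins

**Lemma 4.** *Let $\Lambda$ exceed an absolute constant, let $r\in\{2,\Lambda\}$, and put $K=\Lambda^5$. Let $A$ have parameters $(Q,F,\lambda)$, and let $\lambda\le L\le F$. Then there is an algorithm $A'$ with parameters*
$$\big(K(Q+FL/\lambda),\;KF,\;L\big)$$
*such that, for all $p$, $\varphi$, and $M\ge1$,*
$$\operatorname{val}_M(A')\le\operatorname{val}_{15M}(A)+MK(F/L)\,e^{-\Lambda/2}.$$

The algorithm $A'$ keeps a *committed state* of $A$ and advances it one block at a time. A block is proposed by Algorithm 1 and then accepted or rejected by Algorithm 2. Put $\eta=1/(30\Lambda)$.

**Algorithm 1 (one trial).**

1. Run $A$ from the committed state. Stop when $A$ halts, or just before the first request that would raise the cost of $A$'s coins in this trial above $L$, or the cost of $A$'s estimates in this trial above $QL/F$. If $A$ crashes deliberately, do the same.
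2. Pass the estimates of $A$ on to the oracle.
3. For the $t$-th coin $(g_t,\sigma_t)$ of $A$, put $w_t=\sigma_t^2/(4L)$ and request the estimate $(g_t,\sigma_t,\eta\sqrt{w_t})$. Clip the answer to absolute value at most $\min(0.9,\sigma_t)$, and call the result $m_t$. Draw a sign $Y_t$ with mean $m_t$ and give it to $A$.

Define
$$h_t=\frac{Y_t\,(g_t-m_t)}{1+Y_tm_t},\qquad H=\sum_th_t,\qquad u_t=p(h_t),\qquad R=\prod_t(1+u_t).$$
The functions $h_t$ and $H$ are known to $A'$, while the numbers $u_t$ and $R$ are not. We have
$$1+u_t=\frac{1+Y_t\,p(g_t)}{1+Y_tm_t},$$
so $R$ is the likelihood ratio of the true coins against the proposed ones.

As long as the requests of $A$ are legal, $h_t$ has conditional mean zero given the past, because $Y_t/(1+Y_tm_t)$ does. Moreover,
$$\sum_tw_t\le\tfrac14,\qquad|u_t|\le10\eta\sqrt{w_t},\qquad\|h_t\|_r\le20\sigma_t.\tag{2}$$

**Algorithm 2 (the acceptance test).** Generate a $\mathrm{Poisson}(4)$ number of independent copies of the following sign $\xi$, and accept if all of them equal $+1$.

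1. With probability $1/2$, let $\xi$ be the coin $(H,\,60\Lambda\sqrt L)$.
2. Otherwise, choose a pair $(t,j)$ with $j\ge2$ with probability $w_t^{j/2}/j$. Request $j$ coins $(h_t/\sqrt{w_t},\,40\sqrt L)$, and let $\xi$ be $(-1)^{j+1}$ times their product. If no pair is chosen, let $\xi$ be a fair sign.

All the choices are made before any coin is requested. If they call for more than $c_1\Lambda$ coins, the algorithm crashes.

By (2), the probabilities in Step 2 sum to at most $1/4$. The number of coins used for one copy of $\xi$ has a geometric tail. So for a suitable $c_1$, the limit is exceeded with probability at most $e^{-\Lambda}$.

**The algorithm $A'$.** Repeat trials until one is accepted, and crash if $\lceil15\Lambda\rceil$ trials in a row are rejected. Commit the final state of the accepted trial. If $A$ has halted, return its output. Otherwise, make the request before which the trial stopped, raising its size to $\sqrt L$ if it is a coin of smaller size. Commit the answer and start the next block.

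For the analysis, end a trial early if $A$ makes an illegal request or crashes. In that case $H$ and $R$ are formed from the preceding coins. Call a trial *good* if
$$\Big|\sum_tu_t\Big|\le\tfrac12\qquad\text{and}\qquad\|H\|_r\le60\Lambda\sqrt L,$$
and *bad* otherwise.

**Claim 5.** *Given any history, a trial is bad with probability at most $2e^{-\Lambda}$, and $\mathbb E R^2\le2$. In a good trial, $1/15\le e^{-2}R\le1$.*

*Proof.* By (2), $\sum u_t^2\le25\eta^2$ and $\sum\|h_t\|_r^2\le400L$. Inequality (1) with $q=\Lambda$ gives
$$\mathbb E\Big|\sum u_t\Big|^\Lambda\le6^{-\Lambda}\qquad\text{and}\qquad\mathbb E\|H\|_r^\Lambda\le(20\Lambda\sqrt L)^\Lambda.$$
For $r=2$, the second bound is (1) in the Hilbert space $L_2(p)$. For $r=\Lambda$, apply (1) to $H(x)$ for each $x$, integrate over $p$, and use $\|\sum h_t^2\|_{r/2}\le\sum\|h_t\|_r^2$. By Markov's inequality, each of the two conditions fails with probability at most $3^{-\Lambda}$.

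The conditional mean of $(1+u_t)^2$ is at most $\exp(100\eta^2w_t)$, and $w_t$ is determined before $Y_t$ is drawn. Hence $\mathbb ER^2\le e^{25\eta^2}\le2$.

Finally, $u-u^2\le\ln(1+u)\le u$ for $|u|\le1/2$. A good trial therefore has $-0.51\le\ln R\le0.5$. ∎

**Claim 6.** *After a good trial in which $A$ did not crash, all the coins of Algorithm 2 are legal. Without the limit on the number of coins, the test accepts with probability exactly $e^{-2}R$.*

*Proof.* Legality follows from goodness and (2). The mean of $\xi$ is
$$\frac12\sum_tu_t+\frac12\sum_t\sum_{j\ge2}\frac{(-1)^{j+1}u_t^j}{j}=\frac12\ln R.$$
The number of copies equal to $-1$ is therefore Poisson with mean $2-\ln R$. It is zero with probability $e^{-2}R$. ∎

*Proof of Lemma 4.* We first bound the parameters. Every block except the last, together with the request that follows it, uses more than $L$ of $A$'s coin budget or more than $QL/F$ of its estimate budget. So there are at most $3F/L$ blocks and $48\Lambda F/L$ trials.

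A trial contains at most $L/\lambda$ coins of $A$, and each is replaced by an estimate of cost $4L/\eta^2$. Thus a trial and its test spend at most $QL/F+O(\Lambda^2L^2/\lambda)$ on estimates and $O(\Lambda^3L)$ on coins. The requests between blocks add at most $Q$ and $4F$, respectively. Every coin of $A'$ costs at least $L$. This gives the stated parameters.

We now bound the value. For a state $s$ of $A$, let $V(s)\in[0,15M]$ be the value of the game from $s$ when a crash pays $15M$. This function has the following properties.

- It equals its average over a random choice of $A$, and over a legal coin tossed with its true mean.
- It does not increase under any valid answer to a legal estimate.
- It equals $15M$ when $A$ is about to crash.

Consider a trial from $s$ that ends in state $s'$. The partial products of $R$ form a martingale. Multiplied by the value of the current state, they form a supermartingale, whatever the oracle does. Hence
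$$\mathbb E\big[R\,(V(s')-V(s))\big]\le0.\tag{3}$$

Call a run of $A'$ *spoiled* as soon as $A$ crashes (in a trial or between blocks), a trial is bad, or $A'$ crashes deliberately. Until then, all the requests of $A'$ are legal. Let $\Phi$ be the value $V$ of the committed state, and set $\Phi=M$ once the run is spoiled. Initially $\Phi=\operatorname{val}_{15M}(A)$, and at the end $\Phi$ is at least the payoff of $A'$. It suffices to bound the expected increase of $\Phi$.

A request between blocks does not increase $\Phi$ in expectation. For a trial from $s$, there are three cases.

- If the trial is good and $A$ does not crash, Claim 6 bounds the expected increase by $e^{-2}R\,(V(s')-V(s))+Me^{-\Lambda}$.
- If the trial is good and $A$ crashes, the increase is $M-V(s)$. This is at most $e^{-2}R\,(V(s')-V(s))$, because $V(s')=15M$ and $1/15\le e^{-2}R\le1$.
- If the trial is bad, the increase is at most $M$.

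By (3), Claim 5, and the Cauchy–Schwarz inequality, the expected increase in one trial is at most
$$15Me^{-2}\,\mathbb E[R\,\mathbf 1_{\rm bad}]+3Me^{-\Lambda}\le8Me^{-\Lambda/2}.$$

It remains to account for the limit on the number of trials. A trial is rejected without spoiling the run with probability at most $14/15$. So the limit adds at most $Me^{-\Lambda}$ per block. Summing over all trials and blocks proves the lemma. ∎

### C. Removing all coins

**Theorem 7.** *Let $N$ exceed an absolute constant, and let $\Lambda=14\ln N$, $r\in\{2,\Lambda\}$, and $1/N\le\delta\le1$. Let $A$ have parameters $(Q,F,\lambda)$ with $F/\lambda\le N^2$, and suppose that $A$ never crashes. Then there is an algorithm $B$ that requests no coins, whose estimates cost at most $(Q+F)\,\Gamma(N)/\delta^2$, and such that*
$$\operatorname{val}_1(B)\le\operatorname{val}_1(A)+\delta/2\qquad\text{for all }p\text{ and }\varphi.$$

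*Proof.* Put $K=\Lambda^5$ and $b=K\exp(\sqrt{\ln N\ln K})$. Start from $A_0=A$, with parameters $(Q_0,F_0,\lambda_0)=(Q,F,\lambda)$. While $F_i\ge b\lambda_i$, apply Lemma 4 with $L=b\lambda_i$. This gives an algorithm $A_{i+1}$ with parameters
$$Q_{i+1}=K(Q_i+bF_i),\qquad F_{i+1}=KF_i,\qquad\lambda_{i+1}=b\lambda_i.$$
Each step divides $F_i/\lambda_i$ by $b/K$. The process therefore stops after $J\le2\sqrt{\ln N/\ln K}+1$ steps, with
$$F_J=K^JF,\qquad Q_J\le K^J(Q+JbF).$$

For large $N$, each of $J$, $15^J$, and $K$ is at most $N$. Chaining the bounds of Lemma 4 gives
$$\operatorname{val}_1(A_J)\le\operatorname{val}_{15^J}(A)+J\,15^JKN^2e^{-\Lambda/2}\le\operatorname{val}_1(A)+\delta/4,$$
where we used the assumption that $A$ never crashes.

The algorithm $A_J$ requests fewer than $b$ coins. To obtain $B$, replace each coin $(g,\sigma)$ by the estimate $(g,\sigma,\delta/(2b))$, followed by a toss with the estimated mean clipped to $[-1,1]$. Each replacement changes the law of one toss by at most $\delta/(4b)$ in total variation. So $\operatorname{val}_1$ increases by at most $\delta/4$ in all.

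The cost of $B$ is at most $Q_J+4b^2F_J/\delta^2$. Both $K^J$ and $b$ are $\exp(O(\sqrt{\ln N\ln\ln N}))$, which gives the stated bound. ∎

## V. Protocols and statistical queries

Put $N=\max(n/\delta,N_0)$ for a large absolute constant $N_0$, and $\Lambda=14\ln N$. We take $r=2$ for one-bit protocols and $r=\Lambda$ for private protocols.

### A. From protocols to mixed algorithms

**Lemma 8.** *For every protocol with $n$ players there is a mixed algorithm that never crashes and whose output, against every oracle, is within total variation distance $\delta/4$ of $P_p$. Its parameters are as follows.*

- *For a one-bit protocol, $Q=F=O(n\ln N/\delta)$ and $\lambda=1$.*
- *For a $\varrho$-private protocol, $Q=0$, $F=64\varrho^2n/\delta$, and $\lambda=4\varrho^2$.*

*Proof.* We simulate the players in order.

*One bit.* We need a bit with mean $\mu=p(f)$. Request the estimate $(f,1,0.1)$. If the answer exceeds $1/2$, replace $f$ by $1-f$ and complement the result at the end. Now $\mu\le0.6$.

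Start with $a=1$. We maintain the invariant that $\mu\le0.6a$ and that a bit with mean $\mu/a$ is required. Since $\|f/a\|_2^2\le\mu/a^2\le1/a$, the estimate $(f/a,\,a^{-1/2},\,0.05)$ is legal. Request it.

- If the answer is at least $1/4$, then $\mu/a\in[0.2,0.6]$. The coin $(2f/a-1,\,3a^{-1/2})$ is legal and gives the required bit.
- Otherwise $\mu/a<0.3$. With probability $1/2$ return $0$, and with probability $1/2$ halve $a$ and repeat.

The resulting bit has mean exactly $\mu$, whatever the oracle does. The value $a$ is reached with probability at most $a$, and that step costs $O(1/a)$.

We return $0$ once $a<\delta/(8n)$. This affects some player with probability at most $\delta/8$, and makes the expected total cost $O(n\ln N)$. We also halt with a default output if the cost is about to exceed $8/\delta$ times this bound. By Markov's inequality, that has probability at most $\delta/8$.

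*Local privacy.* To simulate a channel $W$, fix $x_0\in\mathcal X$ and draw $y\sim W(\cdot\mid x_0)$. Request the coin $(g,2\varrho)$, where
$$g(x)=\frac{2\,W(y\mid x)}{(1+e^\varrho)\,W(y\mid x_0)}-1.$$
Privacy gives $|g|\le\min(0.9,2\varrho)$, so the coin is legal. Return $y$ if the coin is $+1$, and otherwise draw again.

One attempt returns $y$ with probability $\sum_xp(x)W(y\mid x)/(1+e^\varrho)$. So the message has the correct law, and the expected number of attempts is less than $4$. Halting after $16n/\delta$ attempts in total adds error at most $\delta/4$. ∎

### B. From estimates to statistical queries

*Proof of Theorem 1.* Apply Theorem 7 to the algorithm of Lemma 8. We obtain an algorithm $B$ that requests only estimates. Its cost satisfies the bound in Theorem 1, and in particular is at most $N^4$.

It remains to answer an estimate $(g,\sigma,\tau)$ with statistical queries. Rescale so that $\sigma=1$; then $\tau\ge N^{-2}$. If $\tau\ge1$, the answer $0$ is valid for a legal request and needs no query. So assume $\tau<1$.

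*Additive oracle, $r=\Lambda$.* If $\|g\|_\Lambda\le1$, clipping $g$ to $[-e,e]$ changes its mean by at most $e^{1-\Lambda}\le\tau/2$. One query of tolerance $\tau/(4e)$ to the rescaled clipped function now suffices.

*Root oracle, $r=2$.* We estimate the positive and negative parts of $g$ separately, each to within $\tau/2$. So let $g\ge0$ and $p(g^2)\le1$. Put $I=\lceil\log_2(8/\tau)\rceil$ and
$$f_0=g\,\mathbf 1\{g\le1\},\qquad f_i=2^{-i}g\,\mathbf 1\{2^{i-1}<g\le2^i\}\quad(1\le i\le I).$$
Then $p(f_i)\le4^{1-i}$, and the part of $g$ above $2^I$ has mean at most $\tau/8$.

Query each $f_i$ with tolerance $\tau'=\tau/(32(I+1))$. The answers satisfy $|v_i-p(f_i)|\le2^{2-i}\tau'+\tau'^2$. Hence $\sum_i2^iv_i$ differs from $p(g)$ by at most
$$\tau/8+4(I+1)\tau'+2^{I+1}\tau'^2<\tau/2.$$
The cost is $O(\ln^3N/\tau^2)$, and the logarithmic factor is absorbed in $\Gamma$.

In both cases, every legal request receives a valid answer, and the cost bound holds whether or not the requests are legal. The resulting query algorithm thus runs $B$ against some oracle until $B$ crashes, after which its output is immaterial.

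Take $\varphi$ to be the indicator of a set $S$ of outputs. Then the output lies in $S$ with probability at most $\operatorname{val}_1(B)\le P_p(S)+3\delta/4$. Since $S$ is arbitrary, the theorem follows. ∎

### C. Consequences

The converse simulation is standard. We record it in a form that gives the normal form mentioned in Section I-A.

**Proposition 9.** *An algorithm of cost $Q\ge1$ with a root oracle can be run, with additional error $\delta$, by $O(Q\ln(2Q/\delta))$ one-bit players. The referee needs only the number $Z$ of ones sent by each group, and tolerates an adversarial change of up to $\sqrt Z$ in each count. With an additive oracle, $O(Q\ln(2Q/\delta)/\varrho^2)$ $\varrho$-private players suffice.*

*Proof.* For a query $(f,\tau)$, let $s=\lceil4\ln(2Q/\delta)/\tau^2\rceil$ fresh players each send $1$ with probability $f(x)$. Relative entropy dominates squared Hellinger distance, so the Chernoff bound gives
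$$\Pr\Big[\big|\sqrt{Z/s}-\sqrt{p(f)}\big|>\tau/2\Big]\le2e^{-s\tau^2/4}\le\delta/Q.$$
Changing $Z$ by at most $\sqrt Z$ moves $\sqrt{Z/s}$ by at most $1/\sqrt s\le\tau/2$. There are at most $Q$ queries, so all the answers are valid with probability at least $1-\delta$. For private players, use randomized response and Hoeffding's inequality. ∎

Corollary 2 follows from Theorem 1 and Proposition 9. For longer messages we use distributed simulation. It is proved in [1] that $O(k)$ one-bit players, in expectation, let the referee produce an exact sample from an unknown distribution on $k$ symbols. Applying this to the law of each $\ell$-bit message, and then applying Theorem 1, gives the following bound.

**Corollary 10.** *If a sequentially interactive protocol with $n$ players, each sending $\ell$ bits, solves $\mathcal P$ with error $\beta$, then $Q(\mathcal P,\beta+\delta)\le(2^\ell n)^{1+o(1)}$ for every constant $\delta>0$.*

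Interaction is known not to help for identity testing in total variation [3]. The same is nearly true for every set of alternatives. The argument below is the usual one for decision problems with statistical queries [8].

**Corollary 11.** *Suppose that $n$ interactive one-bit players can test $p=q$ against $p\in\mathcal A$ with error $1/12$, where $q$ is known and $\mathcal A$ is arbitrary. Then $n^{1+o(1)}$ players can do so with a public-coin simultaneous protocol. The same holds for $\varrho$-private players.*

*Proof.* Theorem 1 gives a query algorithm with error at most $1/5$. Using public coins, run it with the answers $q(f_t)$. This produces a list of queries $(f_t,\tau_t)$ and a verdict.

As in Proposition 9, estimate all the $\sqrt{p(f_t)}$ simultaneously to within $\tau_t/3$, with failure probability $1/100$. Reject if some estimate differs from $\sqrt{q(f_t)}$ by more than $\tau_t/2$. Otherwise return the verdict.

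Suppose the estimates are accurate. If $p=q$, no discrepancy is found. If $p\in\mathcal A$ and no discrepancy is found, then all the answers were valid for $p$. In both cases the total error is at most $1/5+1/100$, and repetition reduces it to $1/12$. The private case is the same without the square roots. ∎

## VI. Adaptivity is necessary

*Proof of Theorem 3.* Let $\mathcal X=[d]\times\{0,1\}\times\{\pm1\}$. For $s\in\{\pm1\}^d$ and $\theta\in[-\frac12,\frac12]^d$, define
$$p(i,0,y)=\frac{\mathbf 1\{y=s_i\}}{2d},\qquad p(i,1,y)=\frac{1+y\theta_i}{4d}.$$
We are promised that $\langle s,\theta\rangle=\pm\sqrt d$, and must find the sign with error at most $1/3$.

*Upper bound.* A set of $O(d\log d)$ samples reveals $s$ with high probability. Once $s$ is known, the statistic equal to $s_iy$ on $(i,1,y)$ and to $0$ elsewhere has mean $\pm1/(2\sqrt d)$. So $O(d)$ further samples reveal the sign. The private-coin simultaneous protocol of [1] supplies all these samples using $O(d^2\log d)$ players.

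*Lower bound.* Let a non-adaptive algorithm have cost at most $c_2d^3/\ln^2d$, where $c_2$ is small. Fix its random choices, and hence its queries $(f_t,\tau_t)$.

Choose $s$ and a sign $b$ uniformly at random, and put $\hat s=s/\sqrt d$. Let $Z$ be a centered Gaussian vector in $\hat s^\perp$ with variance $\omega^2=1/(100\ln d)$ in every direction. Set $\theta=Z+b\hat s$. Then $\langle s,\theta\rangle=b\sqrt d$, and $\theta\in[-\frac12,\frac12]^d$ with probability $1-o(1)$.

Define $\gamma_t\in[-1,1]^d$ by $\gamma_t(i)=f_t(i,1,1)-f_t(i,1,-1)$. For a number $a_t(s)$ that does not depend on $\theta$,
$$p(f_t)=a_t(s)+\frac{\langle\gamma_t,\theta\rangle}{4d},\qquad\text{and}\qquad p(f_t)\ge\frac{|\gamma_t|^2}{8d},\tag{4}$$
where $|\cdot|$ is the Euclidean norm.

Call a query *fine* if $\tau_t<8\sqrt{\ln d}/d$. The cost bound allows at most $64c_2d/\ln d$ fine queries. Let $\Pi$ be the projection onto the orthogonal complement of their vectors $\gamma_t$. Put $\alpha=|\Pi\hat s|^2$ and $w=\Pi\hat s/\alpha$.

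Since $\mathbb E[1-\alpha]\le64c_2/\ln d$, Markov's inequality gives
$$1-\alpha\le6400c_2/\ln d\le1/2$$
with probability at least $0.99$. There are at most $d^3$ queries. By Hoeffding's inequality, with probability $1-o(1)$ all of them satisfy
$$|\langle\gamma_t,\Pi\hat s\rangle|\le4|\gamma_t|\sqrt{(\ln d)/d}.$$

On these events, the oracle answers with the expression in (4) evaluated at $\theta-bw$, clipped to $[0,1]$. Outside them, it answers exactly.

We check that these answers $v_t$ are valid. Fine queries, and queries with $\gamma_t=0$, are answered exactly. For any other query, (4) gives
$$\big|\sqrt{v_t}-\sqrt{p(f_t)}\big|\le\frac{|v_t-p(f_t)|}{\sqrt{p(f_t)}}\le\frac{|\langle\gamma_t,w\rangle|}{|\gamma_t|\sqrt d}\le\frac{8\sqrt{\ln d}}d\le\tau_t.$$

The answers depend only on $s$ and on $\theta-bw=Z+b(\hat s-w)$. The vector $\hat s-w$ lies in $\hat s^\perp$, and its squared length is $1/\alpha-1\le2(1-\alpha)$. Given $s$, the laws of $Z+b(\hat s-w)$ for $b=1$ and $b=-1$ are therefore within total variation distance
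$$|\hat s-w|/\omega=O(\sqrt{c_2})\le0.1.$$
The algorithm finds $b$ with probability at most $0.56+o(1)$. This remains true after averaging over its random choices, so its error exceeds $1/3$ on some instance. ∎
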